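\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Hu}{{\mathcal H}}
\newcommand{\K}{{\mathcal K}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{A $\pi/2$-stability theorem for Wright type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study autonomous scalar equations with negative feedback and a discrete or distributed delay. Under a monotone form of the generalized Yorke condition, we raise the global stability bound from $3/2$ to its optimal value $\pi/2$. This proves the generalized Wright conjecture for nonlinearities with negative Schwarz derivative, and gives a proof of Wright's original conjecture that can be checked by hand. We also disprove the version of the conjecture with a friction term.
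\end{abstract}

\maketitle

\section{Introduction and main result}

This paper gives a sharp global stability condition for the equation
\begin{equation}\label{d}
x'(t)=\int_{[0,1]} f(x(t-\tau))\,d\mu(\tau),
\end{equation}
where $\mu$ is a Borel probability measure. The principal case is the Wright type equation
\begin{equation}\label{w}
x'(t)=f(x(t-1)).
\end{equation}

We begin with the results that lead to our hypotheses. For $f(x)=\alpha(e^{-x}-1)$, Wright \cite{wr} proved that zero attracts all solutions of (\ref{w}) if $0<\alpha\le 3/2$. Myshkis and Yorke \cite{yo} found the same constant for linear and sublinear nonautonomous equations. Liz, Tkachenko and Trofimchuk \cite[Theorem 2]{ltt} unified these theorems through a \emph{generalized Yorke condition}, which compares the nonlinearity with
$$
r(x)=\frac{ax}{1+bx},\qquad a<0 .
$$
For (\ref{d}) with $xf(x)<0$, $x\ne0$, their theorem says that all solutions tend to zero if $f/r\le 1$ on the set $1+bx>0$, $x\neq 0$, and $|a|\le 3/2$ (with $|a|<3/2$ if $b=0$). They allow variable delays, and in that generality $3/2$ is optimal.

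For autonomous equations, linearization suggests the constant $\pi/2$. It is the correct one for linear equations with distributed delay \cite{kr}. For Wright's equation its sufficiency is Wright's conjecture. This was proved for $\alpha\le 1.5706$ by B\'anhelyi, Csendes, Krisztin and Neumaier \cite{bckn}, and completed by van den Berg and Jaquette \cite{bj}. Both proofs rely on extensive validated computations for the specific nonlinearity.

Liz, Pinto, Robledo, Tkachenko and Trofimchuk \cite[Conjecture 1.2]{lprtt} conjectured that $\pi/2$ is the threshold in (\ref{w}) for every $f\in C^3(\R,\R)$ with the following properties:
\begin{enumerate}
\item[{\bf (A1)}] $f'(0)<0$, and $xf(x)<0$ for $x\ne0$.
\item[{\bf (A2)}] $f$ is bounded below, and either it has no critical point or its only critical point is a local extremum.
\item[{\bf (A3)}] $Sf=f'''/f'-\frac32(f''/f')^2<0$ wherever $f'\neq0$.
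\end{enumerate}
They proved global attractivity for $|f'(0)|\le3/2$. The best subsequent result known to us is due to D\'{\i}az, Has\'{\i}k, Kopfov\'a and Trofimchuk \cite{dhkt}. Using interval arithmetic, they reach $|f'(0)|\le 37/24$ for decreasing $f$. They also deduce the conjecture from \cite{bckn} when $f$ is decreasing and $f''(0)=0$. Bal\'azs and R\"ost \cite{br} showed that a subcritical Hopf bifurcation cannot provide a counterexample.

We obtain the constant $\pi/2$ under three hypotheses {\bf (P)}:
\begin{enumerate}
\item[{\bf (P1)}] $f\in C^1(\R,\R)$ is bounded below or above, and $xf(x)<0$ for $x\neq0$.
\item[{\bf (P2)}] For some $a<0$ and $b\in\R$, the quotient $\lambda=f/r$ satisfies
$$
\lambda(x)\le 1,\quad x\lambda'(x)\le0\qquad\text{whenever } x\neq0,\ 1+bx>0 .
$$
\item[{\bf (P3)}] Either $\mu$ is a point mass or $f$ is nonincreasing.
\end{enumerate}

\begin{theorem}\label{main}
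Let {\bf (P)} hold with $|a|\le\pi/2$. If $b=0$, assume also that $|f(x)|<\frac{\pi}{2}|x|$ for $x\ne0$. Then the zero solution of (\ref{d}) is globally asymptotically stable.
\end{theorem}

In Section 3 we deduce the conjecture, including the endpoint and the unimodal case:

\begin{theorem}\label{gw}
Let $f\in C^3(\R,\R)$ satisfy {\bf (A1)}--{\bf (A3)}. The zero solution of (\ref{w}) is globally asymptotically stable if and only if $|f'(0)|\le\pi/2$. If $f$ is decreasing, this inequality is also sufficient for (\ref{d}), for every $\mu$.
\end{theorem}

We also show there that the extension of the conjecture to equations with friction, proposed in \cite[Conjecture 2.1]{siam}, is false.

\begin{remark}
\begin{enumerate}
\item By Theorem \ref{gw} and its proof, $\pi/2$ cannot be increased in Theorem \ref{main}.
\item The first inequality in {\bf (P2)} is the generalized Yorke condition. The second says that $f/r$ does not increase as $x$ moves away from zero. We do not know whether it can be omitted.
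\item The proof maximizes an explicit function of $(x(t),x'(t))$ over a compact invariant set. Comparison of orbits in this plane goes back to Kaplan and Yorke \cite{ky}, and the analysis of tangencies is in the spirit of Cao \cite{cao}. The preliminary estimates in Lemmas \ref{ext} and \ref{box} are those of Wright, in the rational form used in \cite{lprtt,ltt}.
\end{enumerate}
\end{remark}

Condition {\bf (P2)} persists when $|a|$ is increased, so we take $a=-\pi/2$. Multiply time by $\pi/2$ and, if $b\neq0$, multiply $x$ by $b/5$. Then (\ref{d}) becomes
\begin{equation}\label{g}
x'(t)=-\int_{[0,h]}g(x(t-\tau))\,d\mu(\tau),\qquad h=\frac\pi2 .
\end{equation}
Here $xg(x)>0$ for $x\neq0$, and for $x\ne 0$, $1+bx>0$ we have
\begin{equation}\label{lam}
g=\lambda\rho,\quad 0<\lambda\le1,\quad g'\le\lambda\rho',\qquad
\rho(x)=\frac{x}{1+bx},\quad b\in\{0,5\}.
\end{equation}
With $\lambda(0)=1$, these relations hold at $x=0$ too. The value $b=5$ is chosen to make the coefficients below integers.

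\section{Proof of Theorem \ref{main}}

\subsection{Auxiliary results}
A solution of (\ref{g}) is \emph{complete} if it satisfies the equation on all of $\R$. Complete solutions are of class $C^2$.

\begin{lemma}\label{red}
Every solution of (\ref{g}) exists and is bounded for $t\ge0$. If zero is the only bounded complete solution, then it is globally asymptotically stable.
\end{lemma}

\begin{proof}
Suppose that $g\le C$; the other case of {\bf (P1)} is symmetric. Then $x'\ge -C$. Let $\phi$ be the initial function. If $x(t)<-\|\phi\|-Ch$, then $t>h$ and $x<0$ on $[t-h,t]$, so $x'(t)>0$. Hence $x\ge-\|\phi\|-Ch$ throughout. It follows that $x'$ is bounded above, and the same argument bounds $x$ from above.

If $x(t)\not\to0$, the Arzel\`a--Ascoli theorem, applied to translates of $x$, gives a nonzero bounded complete solution.

If zero is unstable, there are $\varepsilon>0$ and solutions $x_n$, with initial data tending to zero, for which $|x_n|$ first equals $\varepsilon$ at times $t_n\to\infty$. A subsequence of $x_n(t_n+\cdot)$ converges to a solution on $(-\infty,0]$ with $|x|\le|x(0)|=\varepsilon$. Its forward continuation is again a nonzero bounded complete solution.
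\end{proof}

From now on we fix a bounded complete solution. Let $\Hu$ be the closure of its translates under locally uniform convergence. This set is compact and translation invariant, and it consists of bounded complete solutions. By (\ref{g}), the map $x\mapsto(x(0),x'(0))$ is continuous on $\Hu$.

\begin{lemma}\label{ext}
Let $x\in\Hu$, $x'(0)=0\ne x(0)$, and $\epsilon=-\operatorname{sign}x(0)$. Then $x$ has a zero $t_1\in[-h,0)$ such that
$$
|x(0)|\le\int_0^h\max_{t\in[t_1-\tau,t_1]}\epsilon g(x(t))\,d\tau .
$$
\end{lemma}

\begin{proof}
Since $x'(0)=0$, the solution vanishes somewhere in $[-h,0)$. Let $t_1$ be its last zero there. We have $\epsilon g(x)\le0$ on $[t_1,0]$, with equality at $t_1$. Thus $-\epsilon x'(t)\le\max_{[t-h,t_1]}\epsilon g(x)$ for $t\in[t_1,0]$. The right side is nonnegative for all $t\in[t_1,t_1+h]$. Integrate and put $\tau=t_1+h-t$.
\end{proof}

The next lemma deals with nonmonotone feedback.

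\begin{lemma}\label{rec}
Let $\mu$ be the point mass at $\tau_0$. Suppose that $x\in\Hu$, $x'(0)\neq0$ and $g'(x(-\tau_0))<0$. Then there are $t_-<0<t_+$ and $\Lambda>1$ such that $x(0)$ lies between $x(t_-)$ and $x(t_+)$, and $x'(t_-)=x'(t_+)=\Lambda x'(0)$.
\end{lemma}

\begin{proof}
Put $u=x(-\tau_0)\ne0$. There is $u^*$ strictly between $0$ and $u$ with $\Lambda=g(u^*)/g(u)>1$. Let $(t_-,t_+)$ be the maximal interval containing $0$ on which $x(t-\tau_0)/u^*>1$. On this interval $x'$ has constant sign and is bounded away from zero. As $x$ is bounded, both endpoints are finite, and $x'(t_\pm)=-g(u^*)$.
\end{proof}

In the rest of this subsection $b=5$.

\begin{lemma}\label{box}
For all $x\in\Hu$ and $t\in\R$,
$$
(x(t),x'(t))\in R:=[-0.076,\,0.15]\times\left[-\tfrac{3}{35},\,\tfrac{19}{155}\right].
$$
\end{lemma}

\begin{proof}
Suppose that $5x\le M$ for all $x\in\Hu$, where $0<M\le\infty$. Put $L=M/(1+M)$, with $L=1$ if $M=\infty$. Then $5x'\ge-L$, so $5x(t_1-\tau)\le L\tau$ before a zero $t_1$. Lemma \ref{ext}, applied where the minimum over $\Hu$ is attained, gives $5x\ge-\Phi(M)$, with
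$$
\Phi(M)=\int_0^h\frac{L\tau\,d\tau}{1+L\tau}=h-\frac{\ln(1+hL)}{L}.
$$
Similarly, suppose that $5x\ge-m$ on $\Hu$, where $0<m<1$. Then $-5x(t_1-\tau)\le\zeta(\tau):=\min\{m,m\tau/(1-m)\}$. Hence $5x\le\Psi(m)$, with
$$
\Psi(m)=\int_0^h\frac{\zeta\,d\tau}{1-\zeta}=\frac{hm}{1-m}-1-\frac{1-m}{m}\ln(1-m).
$$
We apply these implications alternately, rounding each new bound upward:
$$
\begin{array}{c|ccccccc}
M&\infty&2.26&1.33&1.02&0.89&0.82&0.78\\
\Phi(M)&0.6266&0.5082&0.4495&0.4143&0.3949&0.3830&0.3756\\ \hline
m&0.63&0.51&0.45&0.42&0.40&0.39&0.38\\
\Psi(m)&2.2585&1.3203&1.0159&0.8897&0.8134&0.7774&0.7427
\end{array}
$$
Thus $-0.38\le5x\le0.75$. Equation (\ref{g}) now gives $-\rho(0.15)\le x'\le-\rho(-0.076)$.
\end{proof}

Write $p$ for the variable $x'$, and define
$$
s=\frac{x}{1+3x},\qquad q=\frac{-p}{1+2p},\qquad
V(x,p)=E(s,q)=s^2+(1-4s)^2q^2 .
$$
The level curves of $V$ are modelled on the small periodic orbits born at the Hopf bifurcation of $x'(t)=-\rho(x(t-h))$, although the proof does not use this. We have
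\begin{equation}\label{co}
x=\frac{s}{1-3s},\qquad \rho(x)=\frac{s}{1+2s},\qquad p=\frac{-q}{1+2q},
\end{equation}
and $|s|,|q|\le1/9$ on $R$. Along a solution, $s'=(1-3s)^2p$. We also need
\begin{equation}\label{sig}
0<\sigma(u):=(1+2u)(1-3u)^2=1-4u-3u^2(1-6u)\le1-4u,\quad |u|\le\tfrac19 .
\end{equation}

Let $\Gamma(x,p)=(y,z)=(\rho(x),\rho'(x)p)$, and let $\K$ be the convex hull of $\Gamma(R)$.

\begin{lemma}\label{cvx}
For each $A>0$, the set $\Sigma_A=\{P\in\K: V(\Gamma^{-1}(P))\le A^2\}$ is compact and convex.
\end{lemma}

\begin{proof}
Put $v=1-5y=1/(1+5x)$, so that $z=v^2p$. Let $v_1=1/1.75$, $v_2=1/0.62$ and $\ell=(v_1+v_2)v-v_1v_2$. On $[v_1,v_2]$,
$$
v^2\le\ell\le\frac{(v_1+v_2)^2}{4v_1v_2}\,v^2\le1.295\,v^2 .
$$
The affine inequalities $v_1\le v\le v_2$ and $-\frac3{35}\ell\le z\le\frac{19}{155}\ell$ hold on $\Gamma(R)$, hence on $\K$. With $\xi=x/(1-x)$, we therefore have on $\K$
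$$
-\tfrac19\le p\le\tfrac16,\qquad-\tfrac18\le q\le\tfrac17,\qquad-\tfrac1{14}\le\xi\le\tfrac15 .
$$
In particular $V\circ\Gamma^{-1}$ is smooth on $\K$, and $\Sigma_A$ is compact.

It suffices to show that $V\circ\Gamma^{-1}$ has no positive interior maximum on a segment in $\K$. For vertical segments this is clear, since $s$ is constant and $q$ is strictly monotone. Any other segment can be parametrized by $\xi$, and primes now denote $d/d\xi$. We have
$$
V=\frac{\xi^2+q^2}{(1+4\xi)^2},\qquad y=\frac{\xi}{1+6\xi},\qquad
(1+6\xi)z=\varphi p,\quad\text{where } \varphi=\frac{(1+\xi)^2}{1+6\xi}.
$$
Thus $\varphi p$ is affine in $\xi$ along the segment. The equation $(\varphi p)''=0$ reads
\begin{equation}\label{qq}
q''=\frac{4q'^2}{1+2q}+\frac{(8-12\xi)q'}{(1+\xi)(1+6\xi)}-\frac{50q(1+2q)}{(1+\xi)^2(1+6\xi)^2}.
\end{equation}
At an interior maximum with value $V_0>0$, the function $F=\xi^2+q^2-V_0(1+4\xi)^2$ satisfies $F=F'=0$ and $F''\le0$. The two equalities give
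$$
qq'=\frac{d}{1+4\xi},\quad\text{where } d=4q^2-\xi,\qquad\text{and}\qquad q^2(1-16V_0+q'^2)=V_0 .
$$
In particular $q\ne0$. Put
$$
\kappa=\frac{1+4\xi}{(1+\xi)(1+6\xi)}=1-\frac{3\xi(1+2\xi)}{(1+\xi)(1+6\xi)},\qquad
\gamma=8+4\,\frac{1+4\xi}{1+2\xi}\in[11,14],
$$
so that $(8-12\xi)\kappa-8=\gamma(\kappa-1)$. By (\ref{qq}), the number $Q=\frac12q^2(1+4\xi)^2F''$ equals
\begin{align}
Q&=q^2+\xi^2-4pd^2+(8-12\xi)\kappa dq^2-50\kappa^2(1+2q)q^4\nonumber\\
&=(1-4p)d^2+\gamma(\kappa-1)dq^2+q^2+\big[16-50\kappa^2(1+2q)\big]q^4 .\label{Q1}
\end{align}
Since $q^2\ge49q^4$ and $50(1+2q)<65$, this implies
\begin{equation}\label{Q2}
Q>(1-4p)d^2+(\kappa-1)q^2\big[\gamma d-65(\kappa+1)q^2\big].
\end{equation}
Note that $1-4p>0$.

If $\xi\ge0$, then $0<\kappa\le1$ and $\gamma d\le56q^2$, so (\ref{Q2}) gives $Q>0$.

If $\xi<0$, then $0<\kappa-1\le\frac{21}4|\xi|\le\frac38$ and $\gamma d\ge44q^2$. For $q>0$ we have $p<0$ and $d^2\ge16q^2|\xi|\ge3(\kappa-1)q^2$, so (\ref{Q2}) gives
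$$
Q>(\kappa-1)q^2(3-111q^2)>0 .
$$
For $q<0$ we have $q^2\ge64q^4$, so (\ref{Q1}) gives $Q\ge(36+44\kappa-50\kappa^2)q^4>0$.

In every case this contradicts $F''\le0$.
\end{proof}

The following inequality will exclude a maximum of $V(x(t),x'(t))$ at which $x'\neq0$.

\begin{lemma}\label{alg}
Let $|s|,|q|\le1/9$, $x=s/(1-3s)$, $c=1-4s$ and $n=s-4cq^2$. If $k\in\R$ satisfies
\begin{equation}\label{k}
n(1+2k)+(1-x)^2\sigma(q)k=0,
\end{equation}
then $E(q,k)\ge(1+16q^2)E(s,q)$.
\end{lemma}

\begin{proof}
We have $Dk=-n$, where $D=(1-x)^2\sigma(q)+2n$. We claim that $|D|\le1-4q$. First,
$$
D\ge2n\ge-2\left(\tfrac19+\tfrac{52}{729}\right)>-\tfrac59\ge-(1-4q).
$$
Next, $2x-x^2-2s=(1-x)(5-3x)s^2/c$. Since $x\le1/6$,
$$
(1-4q)(1-x)(5-3x)\ge\tfrac59\cdot\tfrac56\cdot\tfrac92>2 .
$$
Using (\ref{sig}), we obtain
\begin{align*}
1-4q-D&\ge(1-4q)(2x-x^2-2s)-8sq+8cq^2\\
&\ge\frac{2s^2}{c}-8sq+8cq^2=\frac2c\,(s-2cq)^2\ge0 .
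\end{align*}
This proves the claim. Hence $E(q,k)\ge q^2+n^2$. Finally, $(c+4s)^2=1$ gives $q^2+n^2=(1+16q^2)(s^2+c^2q^2)$.
\end{proof}

A maximum at which $x'=0$ is excluded by an estimate of travel times. This is the step that determines the constant $\pi/2$.

\begin{lemma}\label{turn}
Let $x\in\Hu$ and $A>0$. If $V(x(t),x'(t))\le A^2$ for all $t$, with equality at $t=0$, then $x'(0)\neq0$.
\end{lemma}

\begin{proof}
Suppose that $x'(0)=0$, and put $B=-s(0)$. Then $|B|=A\le1/9$ and $|x(0)|=A/(1+3B)$. Take $t_1$ and $\epsilon=\operatorname{sign}B$ from Lemma \ref{ext}, and write
$$
s(t_1-\tau)=B\sin\theta(\tau),\qquad|\theta|\le\pi/2,\quad\theta(0)=0 .
$$
The bound on $V$ means that $(1-4s)|q|\le A\cos\theta$. Where $|\theta|<\pi/2$, relations (\ref{co}) and (\ref{sig}) therefore give
$$
(1+2s)|\theta'|\le\frac{\sigma(s)}{(1-4s)(1+2q)}\le\frac1{1+2q}=1+2p .
$$
Consequently $\frac{d}{d\tau}T(\theta(\tau))\le1$ there, where
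$$
T(\theta)=\theta+2B(1-\cos\theta)+2X(\theta),\qquad X(\theta)=\frac{B\sin\theta}{1-3B\sin\theta}.
$$
So $\theta(\tau)$ cannot reach a value $\theta_0\in(0,\pi/2)$ before time $T(\theta_0)$.

Let $j(\theta)=\rho(X(\theta))/B=\sin\theta/(1+2B\sin\theta)$. This function increases on $[0,\pi/2]$, and $\epsilon g(x(t_1-\tau))\le Aj(\theta(\tau)^+)$, where $u^+=\max\{u,0\}$. Lemma \ref{ext} and Fubini's theorem yield
\begin{equation}\label{J}
\frac1{1+3B}\le\int_0^hj\Big(\max_{[0,\tau]}\theta\Big)\,d\tau
\le\int_0^{\pi/2}j'(\theta)\,(h-T(\theta))^+d\theta=J_0+J_1,
\end{equation}
where $J_0=\int_0^{\pi/2}j'\,(h-T)\,d\theta$ and $J_1=\int_0^{\pi/2}j'\,(T-h)^+d\theta$.

Put $X_1=B/(1-3B)$ and $\Theta=T(\pi/2)-h=2B+2X_1$. Since $\rho$ is concave, its mean value between $0$ and $X_1$ is at most $\rho(X_1/2)=B/(2-B)$. Integrating by parts, we get
\begin{align}
J_0&=1-\frac{\Theta}{1+2B}+\frac2B\int_0^{X_1}\rho(u)\,du\nonumber\\
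&\le1-\frac{2B(2-3B)}{(1-3B)(1+2B)}+\frac{2B}{(1-3B)(2-B)}\nonumber\\
&=\frac1{1+3B}-\frac{7B^2}{(1+2B)(2-B)(1+3B)}.\label{J0}
\end{align}

If $B<0$, then $T\le h$ on $[0,\pi/2]$. Hence $J_1=0$, and (\ref{J0}) contradicts (\ref{J}).

If $B>0$, then $\Theta\le5B\le5/9$. With $\psi=\pi/2-\theta$ we have $T(\theta)-h\le\Theta-\psi$. For $0\le\psi\le\Theta$ we have $\sin\theta\ge1/2$, so
$$
j'(\theta)=\frac{\sin\psi}{(1+2B\sin\theta)^2}\le\frac{\psi}{1+2B}.
$$
Therefore
$$
(1+2B)J_1\le\frac{\Theta^3}{6}\le\frac{125}{54}B^2<\frac{21}{8}B^2\le\frac{7B^2}{(2-B)(1+3B)} .
$$
Together with (\ref{J0}), this again contradicts (\ref{J}).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{red}, it suffices to exclude $\Hu\ne\{0\}$. Let $V$ be as above if $b=5$, and let $V(x,p)=x^2+p^2$ if $b=0$. If $\Hu\neq\{0\}$, compactness provides $x\in\Hu$ and $A>0$ such that
\begin{equation}\label{max}
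V(x(t),x'(t))\le V(x(0),x'(0))=A^2,\qquad t\in\R .
\end{equation}

First, $x'(0)\neq0$. For $b=5$ this is Lemma \ref{turn}. For $b=0$, the inequality $|x'|\le\sqrt{A^2-x^2}$ gives $|x(t_1-\tau)|\le A\sin\tau$ for any zero $t_1$ and $\tau\in[0,h]$. In this case $|g(u)|<|u|$ for $u\ne0$. If $x'(0)$ were zero, Lemma \ref{ext} would give $A<\int_0^hA\sin\tau\,d\tau=A$.

Next, $g'(x(-\tau))\ge0$ for $\mu$-almost every $\tau$. By {\bf (P3)}, this needs proof only when $\mu$ is a point mass. If it fails, take $t_\pm$ and $\Lambda$ from Lemma \ref{rec}. For fixed $p$, the function $V$ is convex in $s$ (in $x$, if $b=0$). Hence
$$
A^2<V(x(0),\Lambda x'(0))\le\max_\pm V(x(t_\pm),x'(t_\pm)),
$$
contrary to (\ref{max}).

Equation (\ref{g}) and its derivative give
\begin{equation}\label{jet}
-(x'(0),x''(0))=\int_{[0,h]}\big(g(u),\,g'(u)p\big)\,d\mu(\tau),\quad (u,p)=(x(-\tau),x'(-\tau)).
\end{equation}

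Let $b=0$. Differentiating at the maximum gives $x''(0)=-x(0)$, so the left side of (\ref{jet}) has length $A$. By (\ref{lam}), the integrand has length at most $A$, and less than $A$ when $u\neq0$. Since $x'(0)\ne0$, we have $u\neq 0$ on a set of positive measure. This is a contradiction.

Let $b=5$. By (\ref{lam}), the integrand equals $\lambda(u)\Gamma(u,\vartheta p)$ for some $\vartheta\in[0,1]$. We have $(u,\vartheta p)\in R$ and $V(u,\vartheta p)\le V(u,p)\le A^2$, so $\Gamma(u,\vartheta p)\in\Sigma_A$. By Lemma \ref{cvx}, $\Sigma_A$ is compact and convex, and it contains the origin. It therefore contains the integrand and the integral. Thus
$$
-(x'(0),x''(0))=\Gamma(\tilde x,\tilde p),\qquad V(\tilde x,\tilde p)\le A^2 .
$$
Let $(s,q)$ be the coordinates (\ref{co}) of $(x(0),x'(0))$; here $q\ne0$. Since $\rho(\tilde x)=-x'(0)=q/(1+2q)$, the coordinates of $(\tilde x,\tilde p)$ have the form $(q,k)$, and $E(q,k)\le A^2$. Also $-x''(0)=q'(0)/(1+2q)^2$ and $\rho'(\tilde x)=(1-3q)^2/(1+2q)^2$. Hence
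$$
s'(0)=-\frac{(1-3s)^2q}{1+2q},\qquad q'(0)=-\frac{(1-3q)^2k}{1+2k}.
$$
In the notation of Lemma \ref{alg}, differentiating at the maximum gives $ns'(0)+c^2q\,q'(0)=0$. As $q\neq0$ and $c/(1-3s)=1-x(0)$, this is (\ref{k}). Lemma \ref{alg} now yields
$$
A^2\ge E(q,k)\ge(1+16q^2)A^2>A^2 .
$$
This contradiction proves the theorem. \qed

\section{Applications and a counterexample}

We first check that a negative Schwarz derivative implies {\bf (P2)}. The bound $\lambda\le 1$ is known \cite[Lemma 2.1]{lprtt}; we also need the monotonicity.

\begin{proof}[Proof of Theorem \ref{gw}]
If $|f'(0)|>\pi/2$, the linearization of (\ref{w}) has a characteristic root with positive real part, so zero is unstable \cite{hl}.

For sufficiency, put $a=f'(0)$, $G=f/a$ and $b=-G''(0)/2$. Let $I$ be the component of $\{G'>0\}$ containing zero. By {\bf (A2)}, $G'\le0$ outside $I$. On $I$ the function $\chi=(G')^{-1/2}$ satisfies $\chi''=-\frac12\chi\,Sf>0$ and $\chi(0)=1$. Thus, for $x\in I\setminus\{0\}$,
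$$
\frac{G(x)}x=\int_0^1\frac{dt}{\chi(tx)^2}>\int_0^1\frac{dt}{(1-t+t\chi(x))^2}=\sqrt{G'(x)} .
$$
Hence $G'(x)<(G(x)/x)^2$ for every real $x\neq0$. It follows that $\beta(x)=1/G(x)-1/x$, extended continuously by $\beta(0)=b$, is strictly increasing on $\R$. For $x\neq 0$ and $1+bx>0$,
$$
\frac1{\lambda(x)}=1+\frac{x}{1+bx}\,(\beta(x)-b).
$$
Both factors in the last term are strictly increasing and vanish at zero. So $\lambda(x)<1$ and $x\lambda'(x)\le0$, and Theorem \ref{main} applies, also when $b=0$.
\end{proof}

\begin{example}
Consider the food-limited population model with distributed delay,
$$
N'(t)=\alpha N(t)\int_{[0,L]}\frac{K-N^l(t-\tau)}{K+\nu N^l(t-\tau)}\,d\mu(\tau),
$$
where $\alpha,K,l,L>0$, $\nu\ge0$, and $\mu$ is a probability measure. Setting $x=\ln(K/N^l)$ and rescaling time, we obtain (\ref{d}) with
$$
f(x)=\alpha lL\,\frac{e^{-x}-1}{1+\nu e^{-x}} .
$$
This function is decreasing and bounded below, and $Sf=-1/2$. By Theorem \ref{gw}, all positive solutions converge to $K^{1/l}$ if
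$$
\frac{\alpha lL}{1+\nu}\le\frac\pi2 .
$$
For constant coefficients and a constant delay, this replaces $3/2$ in \cite[Section 3]{ltt} by the optimal constant. For $\nu=0$ and $l=1$, it is Wright's conjecture, extended to arbitrary delay distributions.
\end{example}

Finally, \cite[Conjecture 2.1]{siam} asserts that local asymptotic stability implies global attractivity for $x'(t)=-\delta x(t)+f(x(t-L))$, $\delta>0$, for a class of $f$ that contains all functions satisfying {\bf (A1)}--{\bf (A3)}. Jim\'enez L\'opez and Parre\~no \cite{jp} disproved its discrete analogue by a local bifurcation analysis. We disprove the conjecture itself with an oscillation of large amplitude.

\begin{theorem}\label{ce}
There is a decreasing analytic function $f$ satisfying {\bf (A1)}--{\bf (A3)} for which the zero solution of
$$
x'(t)=-x(t)+f(x(t-20))
$$
is locally exponentially stable but not globally attracting.
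\end{theorem}

\begin{proof}
Let $c=1.01$ and $\eta=10^{-21}$. Put $f=-cG$, where $G:\R\to(-\infty,1)$ is the inverse of
$$
P(y)=(1-\eta)\frac{y}{1-y}+\eta y,\qquad y<1 .
$$
We have $P'>0$, $P'(0)=1$ and $P'P'''-\frac32(P'')^2=6\eta(1-\eta)(1-y)^{-4}>0$. So $SP>0$, hence $Sf<0$, and {\bf (A1)}--{\bf (A3)} hold. The inequalities $\eta y-1\le P(y)\le y/(1-y)$ give
\begin{equation}\label{G}
G(x)\le(x+1)/\eta\quad(x\in\R),\qquad G(x)\ge1-1/x\quad(x>0).
\end{equation}
The linear equation $x'(t)=-x(t)-cx(t-L)$ is exponentially stable for $L<\arccos(-1/c)/\sqrt{c^2-1}=21.16\ldots$ (see \cite{hl}). This gives local stability.

Call a time $t_0$ \emph{good} if $x(t_0)=1$ and $x(t)\ge e^{t_0-t}$ on $[t_0-20,t_0]$. For the initial function $e^{-t}$, the time $0$ is good.

Given a good time, translate it to $0$. By (\ref{G}), $x'\le-x-c+ce^{t-20}$ on $[0,20]$. Therefore
$$
x(t)\le-c+(1+c)e^{-t}+\tfrac c2e^{t-20}<-1.009,\qquad t\in[8,12].
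$$
By (\ref{G}) again, $f(x(t-20))\ge0.009/\eta$ on $[28,32]$. Since $f+c>0$, variation of constants for $x+c$ gives
$$
x(t)+c\ge0.009\,\eta^{-1}(1-e^{-4})e^{32-t}>30,\qquad t\in[32,72].
$$
Suppose that $x$ later returns to $1$, and let $t_1>72$ be the first such time. Then $x>0$ on $[t_1-40,t_1]$, so $x'\le-x$ on $[t_1-20,t_1]$, and $t_1$ is good.

Thus either $x>1$ eventually, or there are arbitrarily large good times. In both cases $\limsup_{t\to\infty}x(t)\ge1$.
\end{proof}

\begin{remark}
Theorem \ref{ce} does not decide Smith's conjecture (see \cite{siam}), which concerns the particular nonlinearity of Nicholson's blowflies equation.
\end{remark}

\begin{thebibliography}{99}

\bibitem{br} I. Bal\'azs and G. R\"ost, \textit{Hopf bifurcation for Wright-type delay differential equations: the simplest formula, period estimates, and the absence of folds}, Commun. Nonlinear Sci. Numer. Simul. \textbf{84} (2020), 105188.

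\bibitem{bckn} B. B\'anhelyi, T. Csendes, T. Krisztin and A. Neumaier, \textit{Global attractivity of the zero solution for Wright's equation}, SIAM J. Appl. Dyn. Syst. \textbf{13} (2014), 537--563.

\bibitem{bj} J.~B. van den Berg and J. Jaquette, \textit{A proof of Wright's conjecture}, J. Differential Equations \textbf{264} (2018), 7412--7462.

\bibitem{cao} Y. Cao, \textit{Uniqueness of periodic solution for differential delay equations}, J. Differential Equations \textbf{128} (1996), 46--57.

\bibitem{dhkt} M. D\'{\i}az, K. Has\'{\i}k, J. Kopfov\'a and S. Trofimchuk, \textit{Global stability of Wright-type equations with negative Schwarzian}, arXiv:2502.15965 (2025).

\bibitem{hl} J.~K. Hale and S.~M. Verduyn Lunel, \textit{Introduction to Functional Differential Equations}, Springer, 1993.

\bibitem{jp} V. Jim\'enez L\'opez and E. Parre\~no, \textit{L.A.S. and negative Schwarzian derivative do not imply G.A.S. in Clark's equation}, J. Dynam. Differential Equations \textbf{28} (2016), 339--374.

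\bibitem{ky} J.~L. Kaplan and J.~A. Yorke, \textit{On the stability of a periodic solution of a differential delay equation}, SIAM J. Math. Anal. \textbf{6} (1975), 268--282.

\bibitem{kr} T. Krisztin, \textit{On stability properties for one-dimensional functional differential equations}, Funkcial. Ekvac. \textbf{34} (1991), 241--256.

\bibitem{lprtt} E. Liz, M. Pinto, G. Robledo, V. Tkachenko and S. Trofimchuk, \textit{Wright type delay differential equations with negative Schwarzian}, Discrete Contin. Dyn. Syst. \textbf{9} (2003), 309--321.

\bibitem{siam} E. Liz, V. Tkachenko and S. Trofimchuk, \textit{A global stability criterion for scalar functional differential equations}, SIAM J. Math. Anal. \textbf{35} (2003), 596--622.

\bibitem{ltt} E. Liz, V. Tkachenko and S. Trofimchuk, \textit{Yorke and Wright $3/2$-stability theorems from a unified point of view}, arXiv:math/0210453 (2002).

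\bibitem{wr} E.~M. Wright, \textit{A non-linear difference-differential equation}, J. Reine Angew. Math. \textbf{194} (1955), 66--87.

\bibitem{yo} J.~A. Yorke, \textit{Asymptotic stability for one dimensional differential-delay equations}, J. Differential Equations \textbf{7} (1970), 189--202.

\end{thebibliography}
\end{document}
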